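\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\newtheorem{thrm}{Theorem}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thrm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\y}{\mathbf y}
\newcommand{\en}{\mathsf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\O}{\mathcal O}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Off-Diagonal Order for Laughlin--Jastrow States]{Off-Diagonal Long-Range Order for a Class of Laughlin--Jastrow States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study reduced density matrices of planar Jastrow wave functions whose pair factor equals $|x|^{\beta/2}$ at large distances. The modulus of Laughlin's wave function at filling $1/m$ is of this form with $\beta=2m$. Assuming screening in the associated plasma, Girvin and MacDonald predicted in 1987 that its one-body density matrix decays like $|x-y|^{-m/2}$. We prove this without any such assumption, for every $\beta>0$ and for general short-range modifications of the pair factor: in each thermodynamic limit, the one-body density matrix is asymptotic to a positive multiple of $|x-y|^{-\beta/4}$. For finite systems we determine all $k$-body density matrices in the bulk up to constant factors. The proofs rest on the fact that the plasma cannot sustain a shear stress on large scales, whether or not it is a fluid.
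\end{abstract}

\maketitle

\section{Introduction and Main Results}

In \cite{GM}, Girvin and MacDonald proposed that the fractional quantum Hall effect comes with a hidden order. A singular gauge transformation turns Laughlin's wave function \cite{La},
\[
\prod_{i<j}(z_i-z_j)^m\,e^{-\sum_i|z_i|^2/4},
\]
into its modulus, which describes bosons. They argued that the one-body density matrix of these bosons decays only algebraically, like $|z-z'|^{-m/2}$. This \emph{algebraic off-diagonal long-range order} underlies the Ginzburg--Landau theories of the effect \cite{ZHK,Re}. The argument of \cite{GM} assumes that the two-dimensional one-component plasma at inverse temperature $2m$ completely screens two impurities of half the particle charge. The prediction has been tested numerically (see \cite{CL,JPJ} and, for lattice models, \cite{PGP}), but to our knowledge it has not been proved for any $m\ge2$. In this paper we prove it for all $m$, and we show that the exponent does not depend on the pair factor at short distances.

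Let $\beta>0$ and let $v:\R^2\setminus\{0\}\to\R$ be even and of class $C^2$. We assume that for some $r_0>0$
\begin{equation}\label{ass}
\begin{gathered}
v(x)=-\beta\log|x|\ \text{ for }|x|\ge r_0,\qquad \inf_{0<|x|\le r_0}v(x)>-\infty,\\
\sup_{x\ne0}\big(|x||\nabla v(x)|+|x|^2|D^2v(x)|\big)<\infty .
\end{gathered}
\end{equation}
Thus $e^{-v}$ may vanish to any finite order at the origin, or not at all, and near the origin $v$ need be neither radial nor repulsive. Consider the normalized wave function
\[
\Psi_N(x_1,\dots,x_N):=Z_N^{-1/2}\exp\Big\{-\frac12\sum_{i<j}v(x_i-x_j)-\frac{\pi\beta}4\sum_{i=1}^N|x_i|^2\Big\}.
\]
For $v=-2m\log|\cdot|$ this is the modulus of Laughlin's function, scaled to unit density. The particles fill the disc $\D:=B(0,R)$, where $R:=\sqrt{N/\pi}$. For $0<\delta\le1/2$ we write $\D_\delta:=B(0,(1-\delta)R)$. The $k$-body density matrix at $\y=(y_1,\dots,y_{2k})$ is
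\[
\gamma_N^k(\y):=\frac{N!}{(N-k)!}\int_{(\R^2)^{N-k}}\Psi_N(y_1,\dots,y_k,X)\,\Psi_N(y_{k+1},\dots,y_{2k},X)\,dX,
\]
and $\gamma_N:=\gamma_N^1$. We set $\langle x\rangle:=1+|x|$. The notation $f\asymp g$ means that $f/g$ lies between two positive constants which depend only on $v$, $k$ and $\delta$.

Our first result covers all distances, from the microscopic scale up to the size of the system.

\begin{thrm}\label{thm1}
Let $v$ satisfy \eqref{ass}, and fix $k\ge1$ and $\delta$. Then for all sufficiently large $N$ and all $x,y\in\D_\delta$,
\[
\gamma_N(x,y)\asymp\langle x-y\rangle^{-\beta/4}.
\]
More generally, for distinct $y_1,\dots,y_{2k}\in\D_\delta$,
\[
\gamma_N^k(\y)\asymp\prod_{1\le a<b\le2k}\langle y_a-y_b\rangle^{-\beta/4}\prod_{1\le a<b\le k}e^{-[v(y_a-y_b)+v(y_{k+a}-y_{k+b})]/2}.
\]
\end{thrm}

This determines how close the bosons come to condensing.

\begin{cor}\label{cor}
The largest eigenvalue $\lambda_N$ of the operator with kernel $\gamma_N$ on $L^2(\D_\delta)$ satisfies, for large $N$,
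\[
\lambda_N\asymp N^{1-\beta/8}\ \ (\beta<8),\qquad\lambda_N\asymp\log N\ \ (\beta=8),\qquad\lambda_N\asymp1\ \ (\beta>8).
\]
The largest eigenvalue on $L^2(\R^2)$ is $o(N)$, so there is no Bose--Einstein condensation.
\end{cor}

Our main result is the asymptotic law of Girvin and MacDonald, including the existence of the amplitude.

\begin{thrm}\label{thm2}
Let $v$ satisfy \eqref{ass}.
\begin{enumerate}[a)]
\item Every subsequence of $(\gamma_N)_N$ has a further subsequence which converges locally uniformly on $\R^2\times\R^2$. Each limit has the form $\gamma(x-y)$ with $\gamma(0)=1$.
\item For each such limit there is a constant $c_\gamma\in(0,\infty)$ with
\[
\gamma(x)=c_\gamma\,|x|^{-\beta/4}\,(1+o(1))\qquad\text{as }|x|\to\infty .
\]
\end{enumerate}
\end{thrm}

\begin{remark}\leavevmode
\begin{enumerate}[a)]
\item For $v=-2\log|\cdot|$, the measure $\Psi_N^2$ is the Ginibre ensemble and $\gamma_N$ is essentially a joint moment of its characteristic polynomial. The Fisher--Hartwig asymptotics of Bourgade, Dubach, Hartung and Keles \cite{BDHK}, which extend \cite{WW}, then give the case $m=1$ at distances at least $N^\kappa$, $\kappa>0$, with an explicit amplitude. Their proof uses the determinantal structure, and they remark that an analogue for general $\beta$ seems out of reach.

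\item For $v=-\beta\log|\cdot|$ and general $\beta$, the closest results are the local laws of \cite{Le1,BBNY1,AS}, the central limit theorems for smooth linear statistics of \cite{LS,BBNY2,Se}, and the leading order of the maximum of the potential \cite{LLZ,Pe}. Translation invariance of the limiting point processes is due to Lebl\'e \cite{Le2}. At high temperature the plasma has recently been shown to be a fluid \cite{BL}. We use no decay of correlations, and our results include the large values of $\beta$ at which the plasma is expected to crystallize.

\item Jeon, Peterson and Jain \cite{JPJ} found numerical evidence that the exponent $m/2$ does not depend on the form of the wave function. Theorem \ref{thm2} proves such universality in the class \eqref{ass}. It does not cover wave functions that are not products over pairs.

\item We do not compute $c_\gamma$, and we do not show that the limit $\gamma$ is unique. By Theorem \ref{thm1}, all possible amplitudes lie in one compact subset of $(0,\infty)$.
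\end{enumerate}
\end{remark}

The rest of the paper is arranged as follows. Section \ref{sec2} rewrites the density matrices as partition functions of a plasma with impurities and states two estimates for this plasma. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section \ref{sec3}, and Theorem \ref{thm2} in Section \ref{sec4}. The two estimates are proved in Appendix \ref{app}.

\section{Outline of the Method}\label{sec2}

From now on $N$ is large, and $C,c>0$ denote constants depending only on $v$, $k$ and $\delta$. We write $\|\cdot\|$ for the norm of $L^2(\R^2)$.

We use the description of the plasma by electric fields (cf.\ \cite{SS}). Let $g:=-\log|\cdot|$. For a bounded, compactly supported function $\nu$ with $\int\nu=0$, put $E[\nu]:=-(2\pi)^{-1}\nabla g*\nu$. Then $\dv E[\nu]=\nu$ and $\frac12\iint g(x-y)\nu(x)\nu(y)\,dx\,dy=\pi\|E[\nu]\|^2$. If $\Pi$ is the orthogonal projection in $L^2$ onto gradient fields, then
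\begin{equation}\label{proj}
F\in L^2,\quad\dv F=\nu\qquad\Longrightarrow\qquad E[\nu]=\Pi F,\quad\|E[\nu]\|\le\|F\|.
\end{equation}

Fix a smooth radial probability density $\chi_1$ supported in $B(0,1)$, and let $\chi:=K^{-2}\chi_1(\cdot/K)$ and $g_K:=\chi*\chi*g$. By Newton's theorem $g_K\le g$, with equality for $|x|\ge2K$. Moreover $\sup g_K=\sup g_1-\log K$. By \eqref{ass} we can therefore fix $K\ge\max(1,r_0)$ so large that
\[
u:=v-\beta g_K\ge0 .
\]
The function $u$ is integrable, it vanishes for $|x|\ge2K$, and $|x||\nabla u|+|x|^2|D^2u|\le C$.

Up to an additive constant, $g*\one_\D+\frac\pi2|x|^2$ equals the subharmonic function $\zeta_0$ that vanishes on $\D$ and is $\frac\pi2(|x|^2-R^2)-\pi R^2\log(|x|/R)$ outside. The function $\zeta:=\beta\chi*\zeta_0$ vanishes on $B(0,R-K)$, is at most $C$ on $\D$, and satisfies $\zeta(x)\ge c(|x|-R)_+^2$.

Let $k\ge0$ and $\y\in\D_\delta^{2k}$. We call the points $y_a$ \emph{impurities} and define
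\[
b_\y:=\one_\D-\frac12\sum_{a}\chi(\cdot-y_a),\qquad U_\y(X):=\frac12\sum_{a}\sum_iu(x_i-y_a)
\]
for $X=(x_1,\dots,x_{N-k})$. With $\mu:=\sum_i\delta_{x_i}$ and $E:=E[\chi*\mu-b_\y]$, let
\[
H_\y^0(X):=\pi\beta\|E\|^2+\sum_{i<j}u(x_i-x_j)+\sum_i\zeta(x_i),\qquad H_\y:=H^0_\y+U_\y .
\]
Denote by $Q(\y)$ and $Q^0(\y)$ the integrals of $e^{-H_\y}$ and $e^{-H_\y^0}$, and by $P_\y$ and $P^0_\y$ the corresponding probability measures. The symbols $P$, $\E$ and $H$ without indices refer to any one of these systems.

Expanding the square shows that for $k=0$ we have $P=\Psi_N^2\,dX$. Apply this to both factors in the definition of $\gamma_N^k$ and use the parallelogram law for the two fields. This gives
\begin{equation}\label{rep}
\begin{split}
\gamma^k_N(\y)=q_N(\y)\exp\Big\{&\frac\beta4\sum_{a<b\le2k}g_K(y_a-y_b)\\
&-\frac12\sum_{a<b\le k}\big[v(y_a-y_b)+v(y_{k+a}-y_{k+b})\big]\Big\},
\end{split}
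\end{equation}
where $q_N(\y)=c_{N,k}Q(\y)$ and $c_{N,k}$ does not depend on $\y$. Since $e^{g_K(x)}\asymp\langle x\rangle^{-1}$, the predicted power laws are already visible in \eqref{rep}. What has to be proved is that $q_N\asymp1$, and that for $k=1$ its limit tends to a constant as the impurities separate. This is the screening hypothesis of \cite{GM}.

Our first estimate controls the local size of the field,
\[
\Lambda(x):=1+\sup_{B(x,6K)}|E|^2 .
\]
By the divergence theorem, $\mu(B(x,5K))\le C\Lambda(x)^{1/2}$.

\begin{prop}\label{local}
Uniformly in $N$, in $\y$ and in $x\in\D_{\delta/4}$ the following holds.
\begin{enumerate}[a)]
\item $P(\Lambda(x)>t)\le Ce^{-ct}$ for all $t\ge0$.
\item $P(\mu(B(x,\epsilon))\ge1)\to0$ as $\epsilon\to0$. In particular, $\sum_iu(x_i-x)$ is bounded in probability.
\end{enumerate}
\end{prop}

For the pure logarithmic interaction, estimates of this kind are in \cite{AS,Th}. For $k=0$, the number $\mu(B(0,r))$ lies between the integrals of $\chi*\mu=1+\dv E$ over $B(0,r-K)$ and $B(0,r+K)$. Hence
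\begin{equation}\label{count}
\E\,|\mu(B(0,r))-\pi r^2|\le Cr\qquad(2K\le r\le(1-\delta)R).
\end{equation}

We compare partition functions by moving the particles with a map $\id+\psi$, following the transport method of \cite{LS,Se}. To first order in $\psi$, the change of energy minus the logarithm of the Jacobian will turn out to be $A(\psi):=\int a_\psi(x)\,dx$, where
\begin{align*}
a_\psi(x):={}&\pi\beta\big(2E\cdot D\psi\,E-|E|^2\dv\psi\big)(x)\\
&+\sum_i\chi(x-x_i)\Big[2\pi\beta E(x)\cdot(\psi(x)-\psi(x_i))-\dv\psi(x_i)\\
&\hspace{30mm}+\frac12\sum_{j\ne i}\nabla u(x_i-x_j)\cdot(\psi(x_i)-\psi(x_j))\Big].
\end{align*}
This corresponds to the anisotropy of \cite{LS}. It is linear in $\psi$, and
\begin{equation}\label{abound}
|a_\psi(x)|\le C\Lambda(x)\,\omega_\psi(x),\qquad\omega_\psi(x):=\sup_{B(x,5K)}|D\psi| .
\end{equation}
For a matrix $M$ we write $\tau_M$ for $a_\psi$ with $\psi(x)=Mx$. These are the components of the microscopic stress tensor.

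To make room for an impurity one needs $|D\psi|$ of order $r^{-2}$ at distance $r$. Then \eqref{abound} bounds $A(\psi)$ only by a logarithm, which is as large as the main term in \eqref{rep}. However, away from the impurity $D\psi$ is essentially traceless, and our second estimate says that the traceless part of the stress averages out.

\begin{prop}\label{stress}
Let $\mathbf n$ be a unit vector and $Mx:=(x\cdot\mathbf n^\perp)\mathbf n$. For $\ell\ge1$ let $S$ be the rectangle with center $z$ and half-sides $\ell$ along $\mathbf n$ and $\ell^{1/2}$ along $\mathbf n^\perp$. If $B(z,3\ell)$ lies in $\D_{\delta/4}$ and contains no impurity, then
\[
\E\Big|\int_S\tau_M(x)\,dx\Big|\le C\ell^{-1/10}|S| .
\]
\end{prop}

The reason is that a stressed layer can lower its energy by slipping along its long sides. This is the familiar heuristic for why solids flow in true equilibrium (see e.g.\ \cite{SBK}).

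The two propositions lead to Theorem \ref{thm1}. Theorem \ref{thm2} needs a substitute for the decay of correlations. A Mermin--Wagner argument shows that any limit of $q_N$ is a function $q(x-y)$ which oscillates slowly at infinity. We then show that, far from the origin, $q$ is uniformly close to positive-definite functions. Together these properties force $q$ to converge.

\section{Detailed Proof of Theorem \ref{thm1}}\label{sec3}

\subsection*{Transport of the field}
Let $\psi$ be a smooth vector field with $|D\psi|\le1/4$ in operator norm, so that $\Phi:=\id+\psi$ is a diffeomorphism of $\R^2$. Write $\Phi X:=(\Phi(x_i))_i$ and $\Phi\mu:=\sum_i\delta_{\Phi(x_i)}$. Densities $f$ and vector fields $F$ are pushed forward by
\[
(\Phi_*f)\circ\Phi:=\frac f{\det D\Phi},\qquad(\Phi_*F)\circ\Phi:=\frac{D\Phi\,F}{\det D\Phi},
\]
so that $\dv\Phi_*F=\Phi_*\dv F$. We also define the gradient field $\tilde E$ by $\tilde E\circ\Phi:=(D\Phi^{T})^{-1}E$.

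\begin{lemma}\label{transport}
For each smooth vector field $G$ there is a field $F=\Phi_*(E+G)+\sum_ij_{x_i}$ with
\begin{equation}\label{divF}
\dv F=\chi*\Phi\mu-\Phi_*(b_\y-\dv G),
\end{equation}
where $j_{x_i}(\Phi(x))$ depends only on $x$, $x_i$ and the restriction of $\psi$ to $B(x,5K)$. The function
\begin{align*}
\en(x):={}&\pi\beta\big(|F(\Phi(x))|^2\det D\Phi(x)-|E(x)|^2\big)-\sum_i\chi(x-x_i)\log\det D\Phi(x_i)\\
&+\frac12\sum_{i\ne j}\chi(x-x_i)\big[u(\Phi(x_i)-\Phi(x_j))-u(x_i-x_j)\big]
\end{align*}
and the field $F$ satisfy
\begin{equation}\label{second}
|\en-a_\psi|\le C\Lambda\,(\omega_\psi^2+|G|+|G|^2),\qquad|F-\tilde E|\circ\Phi\le C(\Lambda^{1/2}\omega_\psi+|G|).
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in\R^2$ and put $\Phi_s(x):=x+\psi(z)+s(\psi(x)-\psi(z))$ for $s\in[0,1]$. The densities $(\Phi_s)_*\chi(\cdot-z)$ solve the continuity equation with the current $j^s$ given by
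\[
j^s(\Phi_s(x'))=\chi(x'-z)\,\frac{\psi(x')-\psi(z)}{\det D\Phi_s(x')}.
\]
Hence $j_z:=\int_0^1j^s\,ds$ has divergence $\chi(\cdot-\Phi(z))-\Phi_*\chi(\cdot-z)$, and \eqref{divF} follows.

If $\Phi_s(x')=\Phi(x)$, then $|x'-x|\le\frac43|\psi(x)-\psi(z)|\le\frac13|x-z|$. So $j_z(\Phi(x))=0$ for $|x-z|\ge2K$. For $|x-z|<2K$ we have $|x'-x|\le C\omega_\psi(x)$, and therefore
\[
j_z(\Phi(x))=\chi(x-z)(\psi(x)-\psi(z))+\O(\omega_\psi(x)^2).
\]
Consequently
\[
F\circ\Phi=E+D\psi\,E-E\dv\psi+\sum_i\chi(\cdot-x_i)(\psi-\psi(x_i))+\O(\Lambda^{1/2}\omega_\psi^2+|G|).
\]
Only pairs in $B(x,4K)$ contribute to the last sum in $\en(x)$. For these, $|\psi(x_i)-\psi(x_j)|\le\omega_\psi(x)|x_i-x_j|$, so the bracket equals $\nabla u(x_i-x_j)\cdot(\psi(x_i)-\psi(x_j))+\O(\omega_\psi(x)^2)$ by the bound on $D^2u$. Inserting these expansions gives \eqref{second}.
\end{proof}

Suppose now that $\psi$ and $G$ are supported in $\D_{\delta/2}$ and that
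\begin{equation}\label{match}
\Phi_*(b_\y-\dv G)=b_{\y'}
\end{equation}
for some $\y'\in\D_\delta^{2k}$. Define
\[
L(X):=H^0_{\y'}(\Phi X)-H_\y^0(X)-\sum_i\log\det D\Phi(x_i).
\]
By \eqref{proj} and \eqref{divF}, the field in $H^0_{\y'}(\Phi X)$ is $\Pi F$. Since $\Pi\tilde E=\tilde E$ and $\zeta\circ\Phi=\zeta$, we obtain
\begin{equation}\label{L}
\begin{split}
L&=\int\en\,dx-\pi\beta\|(1-\Pi)(F-\tilde E)\|^2\\
&\le A(\psi)+C\int\Lambda\,(\omega_\psi^2+|G|+|G|^2)\,dx .
\end{split}
\end{equation}
A change of variables gives
\begin{equation}\label{change}
Q(\y')=Q(\y)\,\E_\y\exp\{-L(X)-U_{\y'}(\Phi X)+U_\y(X)\}.
\end{equation}

\subsection*{Moving the impurities}
Let $\varphi$ be the probability density obtained by rescaling $\chi_1$ to radius $\delta R/4$. For $z\in\D_\delta$ put
\[
\xi_z:=\frac12E\big[\varphi(\cdot-z)-\chi(\cdot-z)\big]+\frac z2\int_0^1\varphi(\cdot-sz)\,ds .
\]
By Newton's theorem this smooth field is supported in $\D_{\delta/2}$, and
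\begin{equation}\label{xi}
\dv\xi_z=\tfrac12\big(\varphi-\chi(\cdot-z)\big),\qquad|D^j\xi_z(x)|\le C\langle x-z\rangle^{-1-j}\quad(j=0,1,2).
\end{equation}

\begin{lemma}\label{aniso}
For all $z\in\D_\delta$ we have $\E|A(\xi_z)|\le C$.
\end{lemma}

\begin{proof}
We use throughout that $\E\Lambda\le C$ on $\D_{\delta/4}$. By linearity, \eqref{abound} and \eqref{xi},
\[
|a_{\xi_z}(x)-\tau_{D\xi_z(x)}(x)|\le C\Lambda(x)\langle x-z\rangle^{-3},
\]
and this error has a bounded expected integral. The trace part of $D\xi_z$ also contributes at most $C$, because $\int|\dv\xi_z|\le1$. The traceless matrices are spanned by three shears $M$ as in Proposition \ref{stress}. It remains to bound $\E|\int f\tau_M|$ for functions $f$ supported in $\D_{\delta/2}$ with $|f|\le C\langle\cdot-z\rangle^{-2}$ and $|\nabla f|\le C\langle\cdot-z\rangle^{-3}$.

Use a smooth dyadic partition of unity to write $f=\sum_rf_r$, where $r=1,2,4,\dots$ is at most $CR$, the function $f_r$ is supported in $B(z,2r)$, and $|f_r|+r|\nabla f_r|\le Cr^{-2}$. Let $S$ be the rectangle of Proposition \ref{stress} with center $0$ and $\ell=r^{1/2}$. Convolving $f_r$ with the uniform density on $S$ changes it by $\O(\ell/r)$ in $L^1$. Hence
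\[
\E\Big|\int f_r\tau_M\Big|\le C\frac\ell r+\int|f_r(x)|\,\frac1{|S|}\,\E\Big|\int_{x+S}\tau_M\Big|\,dx .
\]
The points $x$ within distance $3\ell$ of an impurity contribute $\O(\ell^2/r^2)$. Proposition \ref{stress} applies to all others, since $\ell\le CR^{1/2}$. The right hand side is therefore $\O(r^{-1/20})$, which is summable over dyadic $r$.
\end{proof}

Given $\y,\y'\in\D_\delta^{2k}$, let $\xi:=\sum_a(\xi_{y_a}-\xi_{y_a'})$, so that $\dv\xi=b_\y-b_{\y'}$. Let $d(x)$ be the minimum of $\langle x-z\rangle$ over the $4k$ points $z$ of $\y$ and $\y'$. We call a smooth field $\psi$ \emph{adapted} to $(\y,\y')$ if it is supported in $\D_{\delta/2}$, vanishes within distance $2K$ of these points, and satisfies
\[
|D\psi|\le1/4,\qquad|\psi-\xi|+|D(\psi-\xi)|\le Cd^{-3}.
\]
Fix a smooth function $\eta:\R^2\to[0,1]$ that vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. If $K'\ge2K$ is a sufficiently large constant, then $\xi\prod_z\eta((\cdot-z)/K')$ is adapted.

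For adapted $\psi$ we have $b_{\y'}\circ\Phi=b_{\y'}$ and $U_{\y'}(\Phi X)=U_{\y'}(X)$, and $b_{\y'}=1$ wherever $D\psi\ne0$. Moreover
\[
\det D\Phi=1+\dv(\psi+J(\psi)),\qquad J(\psi):=\psi_1\,(\partial_2\psi_2,-\partial_1\psi_2).
\]
Thus \eqref{match} holds with
\begin{equation}\label{G}
G:=\xi-\psi-J(\psi),\qquad|G|\le Cd^{-3}.
\end{equation}
Since $\omega_\psi\le Cd^{-2}$ and $\int d^{-3}\le C$, we conclude from \eqref{L}, \eqref{abound} and Lemma \ref{aniso} that
\begin{equation}\label{Lplus}
\E_\y\max(L,0)\le C\qquad\text{for adapted }\psi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\psi$ adapted to $(\y,\y')$. By \eqref{Lplus} and Proposition \ref{local} b), the event $L+U_{\y'}\le C$ has $P_\y$-probability at least $1/2$ for a suitable $C$. As $U_\y\ge0$, relation \eqref{change} gives $Q(\y')\ge cQ(\y)$. Exchanging $\y$ and $\y'$, we see that all values of $q_N$ on $\D_\delta^{2k}$ are comparable.

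To find their size, set $y_{k+a}=y_a$ in \eqref{rep}. The exponential becomes a constant times $\exp\{-\sum_{a<b\le k}u(y_a-y_b)\}$, whose integral over $\D_\delta^k$ is of order $N^k$. The integral of the left hand side is the $k$-th factorial moment of $\mu(\D_\delta)$ under $\Psi_N^2$. By \eqref{count} this is also of order $N^k$. Hence $q_N\asymp1$, and the theorem follows from \eqref{rep}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Schur test and the constant trial function give $\lambda_N\asymp\int_{B(0,R)}\langle x\rangle^{-\beta/4}dx$. By positivity, the largest eigenvalue on $L^2(\R^2)$ is at most $2\lambda_N+2\int_{\R^2\setminus\D_\delta}\gamma_N(x,x)\,dx$. By \eqref{count} the last integral is at most $2\delta N+CR$, and $\delta$ is arbitrary.
\end{proof}

\section{Proofs of Results on the Thermodynamic Limit}\label{sec4}

In this section $k=1$ and $\delta=1/4$, so that $\gamma_N(x,y)=q_N(x,y)e^{\beta g_K(x-y)/4}$ with $q_N\asymp1$.

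\subsection*{Translations and proof of Theorem \ref{thm2} a)}
The following lemma compares two opposite deformations, as in the Mermin--Wagner arguments of \cite{FP,Le2}.

\begin{lemma}\label{MW}
Let $n$ be a large integer, $r\ge10K$ and $B(z_0,2^{n+2}r)\subset\D_\delta$. Assume that each impurity lies either in $B(z_0,r)$ or outside $B(z_0,2^{n+2}r)$. Let $\y^z$ be obtained by translating those in $B(z_0,r)$ by $z$. Then for $|z|\le1$,
\[
\log Q(\y^z)+\log Q(\y^{-z})-2\log Q(\y)\ge-C/n .
\]
\end{lemma}

\begin{proof}
Let $V$ be a smooth divergence-free field, with $C^2$ norm at most $C$, that equals $z$ on $B(0,1)$ and vanishes outside $B(0,3/2)$. Put $r_j:=2^jr$ and $V_j:=V((\cdot-z_0)/r_j)$, and let $\id+\psi_j^\pm$ be the flow of $V_j$ at time $\pm1/n$. Each of these maps is a translation near the supports of the preceding ones. Hence
\[
\Phi^\pm:=(\id+\psi_n^\pm)\circ\dots\circ(\id+\psi_1^\pm)=\id+\psi^\pm,\qquad\psi^\pm:=\sum_{j=1}^n\psi_j^\pm .
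\]
The functions $D\psi_j^\pm$ are supported in disjoint annuli of area $\O(r_j^2)$, where $D\psi^\pm_j=\pm n^{-1}DV_j+\O(n^{-2}r_j^{-2})$. It follows that
\[
\int\omega_{\psi^\pm}^2\le C/n,\qquad\int\omega_{\psi^++\psi^-}\le C/n .
\]
The map $\Phi^\pm$ preserves area. It is the translation by $\pm z$ within distance $2K$ of the inner impurities and the identity within distance $2K$ of the outer ones. So \eqref{match} holds with $G=0$ and $\y'=\y^{\pm z}$, and the two terms $U$ in \eqref{change} cancel. Jensen's inequality and \eqref{L} give
\[
\log Q(\y^{\pm z})-\log Q(\y)\ge-\E_\y A(\psi^\pm)-C/n .
\]
Add the two inequalities and apply \eqref{abound} to $\psi^++\psi^-$.
\end{proof}

Suppose that the inner impurities lie in $B(z_0,r-n)$. Then the sequence $\log q_N(\y^{jz})$, $|j|\le n$, is bounded by Theorem \ref{thm1}, and its second differences are at least $-C/n$. Summing its increments over $\lceil\sqrt n\,\rceil$ steps in either direction, we get
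\begin{equation}\label{slow}
|\log q_N(\y^z)-\log q_N(\y)|\le C/\sqrt n\qquad(|z|\le1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2} a)]
Let $x,y\in\D_\delta$ with $|x-y|\le1$. The function $\chi(\cdot-y)-\chi(\cdot-x)$ is the divergence of a field of size $\O(|x-y|)$ supported in $B(x,2K)$. By \eqref{proj},
\[
H_{(x,y)}-H_{(x,x)}\le C|x-y|\Lambda(x)+\frac12\sum_i\big[u(x_i-y)-u(x_i-x)\big].
\]
By Proposition \ref{local}, the right hand side tends to $0$ in $P_{(x,x)}$-probability as $|x-y|\to0$, uniformly in $x$ and $N$. Thus $\gamma_N(x,y)\ge\gamma_N(x,x)-o(1)$, and likewise with $x$ and $y$ exchanged. Now $\gamma_N(x,y)$ is the scalar product of the bounded vectors $\sqrt N\Psi_N(x,\cdot)$ and $\sqrt N\Psi_N(y,\cdot)$. Their squared distance is $\gamma_N(x,x)+\gamma_N(y,y)-2\gamma_N(x,y)\le o(1)$. So the $\gamma_N$ are equicontinuous, and the Arzel\`a--Ascoli theorem applies.

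For fixed $x$, $y$ and $n$, use \eqref{slow} with $z_0=0$ and $r=|x|+|y|+n+10K$. Letting $N\to\infty$ and then $n\to\infty$ shows that every limit is translation invariant. Finally \eqref{count} gives $\pi r^2\gamma(0)=\pi r^2+\O(r)$, so $\gamma(0)=1$.
\end{proof}

\subsection*{Factorization and proof of Theorem \ref{thm2} b)}

\begin{lemma}\label{pd}
For each $\epsilon>0$ there are $\ell<\infty$ and positive semi-definite kernels $p_N$ on $\D_\delta\times\D_\delta$, bounded uniformly in $N$, such that for all fixed $x,y\in\R^2$ with $|x-y|\ge\ell^3$,
\[
\limsup_{N\to\infty}|q_N(x,y)-p_N(x,y)|\le\epsilon .
\]
\end{lemma}

\begin{proof}
We express all values of $q_N$ through a single reference measure $P^0_{\y}$, where $\y=(z_*,z_*)$ and $z_*:=(R/2,0)$. In this proof $\E$, $E$ and $\Lambda$ refer to this system. Let $\ell$ be large, let $\y'=(x,y)$, and let $N$ be so large that $x,y,z_*$ lie in $\D_\delta$ and have mutual distances at least $\ell^3$. The indices $z,z'$ run over these three points. Put $c_x=c_y:=-1$, $c_{z_*}:=2$ and
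\[
\psi^z:=c_z\,\eta\Big(\frac{\cdot-z}{K'}\Big)\xi_z,\qquad\psi:=\sum_z\psi^z\prod_{z'\ne z}\eta\Big(\frac{\cdot-z'}{2\ell}\Big).
\]
On $B(z,4\ell)$ the fields $\xi_{z'}$, $z'\ne z$, are $\O(\ell^{-3})$. Hence $\psi$ is adapted to $(\y,\y')$ with constants independent of $\ell$, and $|D\psi|\le1/5$ if $K'$ and $\ell$ are large. As in \eqref{change},
\[
q_N(x,y)=\kappa_N\,\E Y,\qquad Y:=e^{-L-U_{\y'}},\qquad\kappa_N:=c_{N,1}Q^0(\y).
\]
Proposition \ref{local} b) gives $Q(\y)/Q^0(\y)=\E e^{-U_\y}\asymp1$. Thus $\kappa_N\asymp1$ and $\E Y\asymp1$.

\emph{Uniform integrability.} Write $\Phi^{-1}=\id+\tilde\psi$. Then $\tilde\psi\circ\Phi=-\psi$ and $(D\tilde\psi)\circ\Phi=(1+D\psi)^{-1}-1$. Together with \eqref{xi}, this shows that $\tilde\psi$ is adapted to $(\y',\y)$. Its function $\tilde L$ satisfies $\tilde L(\Phi X)=-L(X)\ge\log Y$. Under the probability measure $Y\,dP^0_\y/\E Y$, the configuration $\Phi X$ has law $P_{\y'}$. So \eqref{Lplus} and Markov's inequality yield
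\begin{equation}\label{UI}
\E\,[Y\one_{\{Y>t\}}]\le C/\log t\qquad(t>1).
\end{equation}

\emph{Factorization.} We write $\approx$ if the difference of two random variables tends to $0$ in probability as $\ell\to\infty$, uniformly in $x$, $y$ and $N$. By \eqref{L},
\[
L=A(\psi)+\int(\en-a_\psi)-\pi\beta\|(1-\Pi)(F-\tilde E)\|^2 ,
\]
and we treat the three terms in turn. The derivative of $\psi-\sum_z\psi^z$ is $\O(\ell^{-4})$ and is supported in three discs of radius $4\ell$. Hence $A(\psi)\approx\sum_zA(\psi^z)$.

On $B(z,2\ell)$ we have $\psi=\psi^z$. There, by \eqref{G}, $G=G^z+\O(\ell^{-3})$ with $G^z:=c_z\xi_z-\psi^z-J(\psi^z)$. Let $\en^z$, $F^z$ and $\tilde E^z$ be the objects of Lemma \ref{transport} for the pair $(\psi^z,G^z)$. On $B(z,\ell)$ they satisfy
\[
|\en-\en^z|\le C\Lambda\ell^{-3},\qquad|F-F^z|\circ\Phi\le C\ell^{-3},\qquad\tilde E\circ\Phi=\tilde E^z\circ\Phi .
\]
Outside the three discs $B(z,\ell)$ we use \eqref{second}, which gives $|\en-a_\psi|\le C\Lambda d^{-3}$ and $|F-\tilde E|^2\circ\Phi\le C\Lambda d^{-4}$. Therefore
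\[
\int(\en-a_\psi)\approx\sum_z\int_{B(z,\ell)}(\en^z-a_{\psi^z}),\qquad\Big\|F-\tilde E-\sum_zW_z\Big\|\approx0,
\]
where $W_z$ is the restriction of $F^z-\tilde E^z$ to the image of $B(z,\ell)$ under $\id+\psi^z$. Note that $\E\|W_z\|^2\le C$. The kernel of $1-\Pi$ is $\O(r^{-2})$ at distance $r>0$ from the diagonal. So for $z\ne z'$ the scalar product of $W_z$ and $(1-\Pi)W_{z'}$ is $\O(\ell^{-4}\|W_z\|\|W_{z'}\|)$. Altogether,
\begin{equation}\label{fact}
\log Y\approx T_*+T_x+T_y,
\end{equation}
where
\[
T_x:=-A(\psi^x)-\int_{B(x,\ell)}(\en^x-a_{\psi^x})+\pi\beta\|(1-\Pi)W_x\|^2-\frac12\sum_iu(x_i-x),
\]
$T_y$ is given by the same formula, and $T_*$ is the corresponding expression at $z_*$ without the last sum. The variable $T_x$ is defined for every $x\in\D_\delta$ and does not depend on $y$, and $T_*$ depends on neither point. By Lemma \ref{aniso}, \eqref{second} and Proposition \ref{local}, all three are bounded in probability, uniformly in all parameters including $\ell$.

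Now define
\[
p_N(x,y):=\kappa_N\,\E\big[e^{\min(T_*,t)}e^{\min(T_x,t)}e^{\min(T_y,t)}\big].
\]
This kernel is positive semi-definite and bounded by $Ce^{3t}$. By \eqref{UI} we can choose $t$, independently of $\ell$, such that the event $\max(T_*,T_x,T_y)>t$ contributes at most $\epsilon/2$ to $\kappa_N\E Y$. By \eqref{fact}, outside an event whose probability tends to $0$ as $\ell\to\infty$, the integrand in $p_N$ is at most $(1+o(1))Y$, and it equals $(1+o(1))Y$ if $\max(T_*,T_x,T_y)\le t$. The exceptional event contributes $o(1)$ to $p_N$ by boundedness and to $q_N$ by \eqref{UI}. The lemma follows for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} b)]
Along the given subsequence, $q_N(x,y)\to q(x-y)$, where $q\asymp1$ and $\gamma(x)=q(x)|x|^{-\beta/4}$ for $|x|\ge2K$. We have to show that $q$ converges at infinity. Apply \eqref{slow} with $z_0$ at one impurity, $r=n+10K$ and the other impurity far away. This gives
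\begin{equation}\label{osc}
\lim_{|x|\to\infty}\ \sup_{|z|\le1}|q(x+z)-q(x)|=0 .
\end{equation}

Fix $\epsilon>0$ and restrict the kernels of Lemma \ref{pd} to $\Z^2$. Pass to a pointwise limit along a further subsequence. Then average over simultaneous translations of both arguments in growing squares and take a subsequential limit again. We obtain a positive-definite function $p$ on $\Z^2$ with $|p(x)-q(x)|\le\epsilon$ for $|x|\ge\ell^3$.

By Herglotz's theorem, $p$ is the Fourier transform of a finite measure on the torus. Let $\alpha$ be the mass of this measure at $0$. By dominated convergence, the average of $p$ over $x+\{1,\dots,n\}^2$ tends to $\alpha$ as $n\to\infty$, uniformly in $x\in\Z^2$. For fixed $n$, by \eqref{osc}, the same average of $q$ is $q(x)+o(1)$ as $|x|\to\infty$. Hence $\limsup_{|x|\to\infty}|q(x)-\alpha|\le\epsilon$, first on $\Z^2$ and then, by \eqref{osc}, on $\R^2$. Since $\epsilon$ was arbitrary, $q$ has a limit $c_\gamma$. It is positive and finite because $q\asymp1$.
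\end{proof}

\appendix
\section{Estimates for the plasma with impurities}\label{app}

Propositions \ref{local} and \ref{stress} are both proved by lowering the energy of a bad configuration. The induction on scales goes back to \cite{Le1,BBNY1,AS}, and the gluing of fields to the screening construction of \cite{SS}. Because we can afford logarithmic losses, independent resampling of particles is sufficient for the gluing. For a related use of random displacements see \cite{Th}.

\begin{lemma}\label{surgery}
Let $\Omega\subset\R^2$ be a bounded Borel set with $|\Omega|\ge1$, and let $\Theta$ be an area-preserving bijection of $\R^2$. Suppose that for each $X$ in an event $\A$ the following holds. The configuration $\Theta X$ has at most $n$ points in $\Omega$, and some of these can be replaced by independent points, with a common density $p\le1$ on $\Omega$ that may depend on $X$, such that the expected energy of the result is at most $H(X)-t$. Then
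\[
P(\A)\le e^{-t}(2|\Omega|)^n .
\]
\end{lemma}

\begin{proof}
Let $X':=\Theta X$, let $\mathcal J$ be the set of labels of its points in $\Omega$, and let $I\subset\mathcal J$ be the labels that are replaced. By Jensen's inequality and $p\le1$,
\[
e^{-H(X)}\le e^{-t}\int_{\Omega^I}e^{-H(X'_{I^c},X'')}dX'' .
\]
For fixed $I\subset\mathcal J$, integrate the right hand side over all $X'$ whose set of labels in $\Omega$ is $\mathcal J$. The result is $e^{-t}|\Omega|^{|I|}$ times the integral of $e^{-H}$ over the same set. Now sum over $I\subset\mathcal J$ and over $\mathcal J$ with $|\mathcal J|\le n$.
\end{proof}

We will use two further facts. Suppose that at most $n$ of the points are random and independent, each confined to a disc of radius $r\ge2$. Since $\|E[\chi(\cdot-z)-\chi(\cdot-z')]\|^2\le C\log r$ for $|z-z'|\le2r$, adding variances shows that
\begin{equation}\label{var}
\text{the mean of }\|E\|^2\text{ is at most }\|E[\bar\nu]\|^2+Cn\log r,
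\end{equation}
where $\bar\nu$ is the mean of $\chi*\mu-b_\y$. Next, $\chi-\delta_0$ is the divergence of an integrable field supported in $B(0,K)$. So for bounded $\rho$,
\begin{equation}\label{smear}
\chi*\rho-\rho=\dv G\quad\text{with}\quad|G|\le C\|\rho\|_\infty,
\end{equation}
where $G$ is supported within distance $K$ of the support of $\rho$.

\begin{proof}[Proof of Proposition \ref{local}]
a) We begin with a global bound. For independent uniform points in $\D$, the expected energy is $\O(N\log N)$ by \eqref{var} and \eqref{smear}. By Jensen's inequality the partition function is at least $e^{-CN\log N}$. Since $u\ge0$ and $\int e^{-\zeta}\le CN$, we get
\begin{equation}\label{global}
P(\|E\|^2>t)\le e^{-\pi\beta t+CN\log N}.
\end{equation}

Put $W(\ell):=\int_{B(x,\ell)}|E|^2$. Testing $\dv E=\chi*\mu-b_\y$ against a cutoff function bounds $\mu(B(x,8K))$, and hence $|\dv E|$ on $B(x,7K)$, by $C(1+W(10K)^{1/2})$. As $E$ is a gradient, the interior estimate for Poisson's equation gives
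\begin{equation}\label{interior}
\Lambda(x)\le C(1+W(10K)).
\end{equation}
It is thus enough to show $P(W(\ell)>\ell^3)\le Ce^{-c\ell^3}$ for large $\ell$. This event is contained in $\bigcup_{j\ge0}\A_{2^j\ell}$, where
\[
\A_\ell:=\{W(\ell)>\ell^3,\ W(2\ell)\le8\ell^3\}.
\]
So we have to prove $P(\A_\ell)\le e^{-c\ell^3}$ for large $\ell$. For $\ell>\delta R/10$ this follows from \eqref{global}. Let $\ell\le\delta R/10$, so that $B(x,2\ell)\subset B(0,R-K)$.

Put $\Omega:=B(x,3\ell/2)$. On $\A_\ell$, testing against a cutoff function gives $\mu(B(x,7\ell/4))\le C\ell^2$, and \eqref{interior} gives $|E|\le C\ell^{3/2}$ on $\Omega$. Choose a smooth $\theta$ with $\one_{B(x,\ell)}\le\theta\le\one_\Omega$ and $|\nabla\theta|^2\le C\theta/\ell^2$. Let $\rho$ be the function $\theta-\nabla\theta\cdot E$ truncated to the interval $[0,2\theta]$. Then
\begin{equation}\label{trunc}
|\rho-\theta+\nabla\theta\cdot E|=(|\nabla\theta\cdot E|-\theta)_+\le C|E|^2/\ell^2 .
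\end{equation}
Since $\rho=1$ on $B(x,\ell)$, the density $p:=\rho/\int\rho$ is at most $\ell^{-2}$. Independently for each $i$, replace $x_i$ with probability $\theta(x_i)$ by a point of law $p$. With $\bar n:=\int\theta\,d\mu\le C\ell^2$, the mean charge is
\[
\bar\nu=\chi*\big((1-\theta)\mu+\bar np\big)-b_\y=\dv\big((1-\theta)E\big)+\nu_1+\nu_2+\bar n(\chi*p-p),
\]
where $\nu_2:=\bar np-\rho$ and
\[
\nu_1:=\big[\theta\,(\chi*\mu)-\chi*(\theta\mu)\big]+\theta(1-b_\y)+\big[\rho-\theta+\nabla\theta\cdot E\big].
\]
The first bracket is at most $C\ell^{-1}\chi*\mu$ in modulus and is supported within distance $K$ of $\Omega$. Together with \eqref{trunc}, this shows that $\nu_1$ is $\O(\ell)$ in $L^1$ and in $L^\infty$. By neutrality $\int(\nu_1+\nu_2)=0$. As $\nu_2$ is a multiple of $p$, it satisfies the same bounds.

On $B:=B(x,2\ell)$ we have the Poincar\'e--Sobolev inequality $\|f-\bar f\|_{L^8(B)}\le C\ell^{1/4}\|\nabla f\|_{L^2(B)}$, where $\bar f$ is the mean of $f$. By duality, $\nu_1+\nu_2$ is the divergence of a field that vanishes outside $B$ and has norm at most $C\ell^{1/4}\|\nu_1+\nu_2\|_{L^{8/7}}\le C\ell^{5/4}$. Using also \eqref{smear}, we find $\bar\nu=\dv((1-\theta)E+G)$ with $G=0$ outside $B$ and $\|G\|\le C\ell^{5/4}$. By \eqref{proj},
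\[
\|E[\bar\nu]\|^2\le\|E\|^2-W(\ell)+2W(2\ell)^{1/2}\|G\|+\|G\|^2\le\|E\|^2-\ell^3+C\ell^{11/4}.
\]
Removing points can only decrease the terms of $H$ that involve $u$. The new points add $\O(\ell^2)$ to them in expectation, because $p\le\ell^{-2}$ and $u$ is integrable. By \eqref{var}, the expected energy is at most $H(X)-\beta\ell^3$ for large $\ell$. The same bound then holds for some fixed choice of the set of replaced points. Lemma \ref{surgery} with $\Theta=\id$ gives $P(\A_\ell)\le\exp\{-\beta\ell^3+C\ell^2\log\ell\}$, as required.

b) Let $\epsilon\le1$. If $\Lambda(x)\le t$ and $x_i\in B(x,\epsilon)$, replacing $x_i$ by a uniform point of $B(x,1)$ raises the expected energy by at most $Ct$, by \eqref{proj} and the integrability of $u$. Apply Jensen's inequality as in Lemma \ref{surgery}, integrate, and sum over $i$. This gives
\[
P(\mu(B(x,\epsilon))\ge1)\le P(\Lambda(x)>t)+\epsilon^2e^{Ct}\,\E\mu(B(x,1)).
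\]
Let $\epsilon\to0$ and then $t\to\infty$. The last claim follows because $u$ is bounded away from the origin and has range $2K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stress}]
By \eqref{abound} and Proposition \ref{local} we may assume that $\ell$ is large. Choose coordinates in which $z=0$ and $\mathbf n$ is horizontal, and put
\[
h:=\ell^{1/2},\qquad\lambda:=\ell^{1/100},\qquad w:=\lambda^2,\qquad\sigma:=\pm\ell^{-1/5}.
\]
Then $S=[-\ell,\ell]\times[-h,h]$. Let $\mathcal G$ be the event that $|E|\le\lambda$ on $B(0,2\ell)$. By Proposition \ref{local}, $P(\mathcal G^c)\le C\ell^2e^{-c\lambda^2}$. For both signs of $\sigma$ we will show that
\begin{equation}\label{goal}
\A:=\mathcal G\cap\Big\{\sigma\int_S\tau_M\le-4\ell^{6/5}\Big\}\qquad\text{satisfies}\qquad P(\A)\le e^{-\ell^{6/5}}.
\end{equation}
Since $4\ell^{6/5}=|\sigma|\ell^{-1/10}|S|$ and $\E(\int_S\tau_M)^2\le C|S|^2$, the proposition then follows from the Cauchy--Schwarz inequality.

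Let $\Phi:=\id+\sigma M$ and
\[
S_\sigma:=\Phi^{-1}(S),\qquad S':=[-\ell-h,\ell+h]\times[-h-w,h+w],\qquad\Omega:=S'\setminus S .
\]
Then $S_\sigma\subset S'$, and the frame $\Omega$ has width at least $w$ and area $\O(\ell w)$. Let $\Theta$ be the identity outside $S'$, and inside $S'$ let it be the shear $\Phi$ taken modulo the horizontal side length. It preserves area and agrees with $\Phi$ on $S_\sigma$. We will resample all points of $\Theta X$ in $\Omega$. Let $n$ be their number and $\mu^\circ$ the counting measure of the other points of $\Theta X$. On $\mathcal G$, each unit disc near $S'$ contains $\O(\lambda)$ points of $\mu$ and of $\mu^\circ$.

\emph{The resampling density.} Let $F$ and $\en$ be given by Lemma \ref{transport} with $\psi(x)=\sigma Mx$ and $G=0$. On $S$ we have $\dv F=\chi*\Phi\mu-1$ and $|F|\le C\lambda$. Put
\[
F^\circ:=\min(1,\dist(\cdot,\Omega))\,\big(F\one_S+E\one_{\R^2\setminus S'}\big),\qquad\nu:=\chi*\mu^\circ-b_\y+\one_\Omega-\dv F^\circ .
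\]
Then $|\nu|\le C\lambda$, and $\nu$ vanishes at distance more than $2K$ from $\partial\Omega$. Since $F^\circ-E$ has compact support, $\int\nu=|\Omega|-n$.

For each $x$ within distance $2K$ of $\partial\Omega$ choose, measurably, a disc of radius $w/3$ in $\Omega\cap B(x,3w)$, and let $\pi_x$ be the uniform density on it. Put
\[
\nu':=\int\nu(x)\,\pi_x\,dx,\qquad\rho:=\one_\Omega-\nu' .
\]
The support of $\nu$ meets any disc of radius $3w$ in area $\O(w)$, so $|\nu'|\le C\lambda/w\le1/2$. Thus $\rho$ takes values in $[1/2,3/2]$ on $\Omega$, vanishes elsewhere, and has integral $n$. In particular $n\le C\ell w$. We resample with $p:=\rho/n$.

\emph{The energy after resampling.} The mean charge is
\[
\bar\nu=\chi*(\mu^\circ+\rho)-b_\y=\dv F^\circ+(\nu-\nu')+(\chi*\rho-\rho).
\]
The measure $\delta_x-\pi_x$ is the divergence of a field supported in $B(x,3w)$ and bounded by $C/|\cdot-x|$. To see this, spread the mass radially over $B(x,w/3)$ and then translate this disc. Together with \eqref{smear}, this gives $\bar\nu=\dv(F^\circ+G')$, where $|G'|\le C\lambda w=C\lambda^3$ and $G'$ is supported within distance $4w$ of $\Omega$. This set has area $\O(\ell\lambda^2)$. By \eqref{proj},
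\[
\|E[\bar\nu]\|^2\le\int_{S_\sigma}|F\circ\Phi|^2+\int_{\R^2\setminus S'}|E|^2+C\ell\lambda^8 .
\]
We turn to the terms involving $u$. Points in $S$ do not interact with points outside $S'$, since $w>2K$. The removed points contributed nonnegative terms, and the new points add $\O(n\lambda)$ in expectation. For the pairs in $S_\sigma$, the total change differs from the integral over $S_\sigma$ of the last sum in $\en$ only through pairs within distance $4K$ of $\partial S_\sigma$, and hence by $\O(\ell\lambda^2)$. By \eqref{var} and \eqref{second}, the expected energy exceeds $H(X)$ by at most
\[
\int_{S_\sigma}\en+C\ell\lambda^8\le\sigma\int_S\tau_M+C\sigma^2\lambda^2\ell h+C\ell\lambda^8 .
\]
Here we used that $S$ and $S_\sigma$ differ by a set of area $\O(h^2)=\O(\ell)$. The last two terms are $\O(\ell^{1.12})$. So on $\A$ the expected energy is at most $H(X)-3\ell^{6/5}$. Since $n\log(2|\Omega|)\le C\ell^{1.02}\log\ell$, Lemma \ref{surgery} yields \eqref{goal}.
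\end{proof}

\end{document}
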